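\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\tol}{\mathrm{TOL}}
\newcommand{\E}[1]{\mathrm{E}\!\left[#1\right]}
\newcommand{\prob}[1]{\mathbb{P}\!\left[#1\right]}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hmin}{h_{\min}}
\newcommand{\Hset}{\mathcal{H}}

\title{Optimized multilevel hierarchies for counting\\
spanning trees and arborescences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We estimate the number of spanning trees of a graph with $n$ vertices, $m$
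edges and polynomially bounded weights, to relative accuracy $\tol$, with work
\[
 \Bigl(m+\min\bigl\{(mn/\tol)^{2/3},\;n^{3/2}/\tol\bigr\}\Bigr)\,
 n^{o(1)}\log^{O(1)}(2/\tol).
\]
At fixed accuracy this is $n^{4/3+o(1)}$ for sparse graphs and
$m^{1+o(1)}+n^{3/2+o(1)}$ for all graphs. It improves the bounds
$\widetilde O(m^{3/2})$ and $m^{1+o(1)}+n^{15/8+o(1)}$. The same work suffices
for the arborescences and Euler circuits of an Eulerian directed graph, and for
the determinant associated with any absorbing Markov chain whose absorption
times are polynomially bounded. The estimator is a multilevel Monte Carlo sum
over nested random subsets of the vertices. Each term is approximated by a
local linear system, and the remainder is sampled by random walks. The bounds
follow from optimizing the separation between levels, the sizes of the local
systems and the numbers of samples.
\end{abstract}

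\section{Introduction}\label{s:intro}

Spanning trees have been counted by determinants since
Kirchhoff~\cite{kirchhoff}, and Tutte~\cite{tutte} extended the formula to the
arborescences of a directed graph. For a graph with $n$ vertices and $m$ edges,
this gives an algorithm with the cost of matrix multiplication. Linear systems
in the same matrices can be solved in nearly linear time, even for directed
graphs~\cite{ckppsv,ckkpprs}. The determinant, however, is a product of $n$
pivots, and computing these by $n$ solves takes time about $mn$. Durfee,
Peebles, Peng and Rao~\cite{dppr} showed that about $n^{3/2}$ sampled edges
suffice to preserve the number of spanning trees approximately. They obtained
relative accuracy $\tol$ in time $\widetilde O(n^2\tol^{-2})$, where
$\widetilde O$ hides logarithmic factors. Chu et al.~\cite{cgpssw} reduced this
to $m^{1+o(1)}+n^{15/8+o(1)}\tol^{-7/4}$ through faster estimation of effective
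resistances. Liu, Peng and Yang~\cite{lpy} then reached
$\widetilde O(m^{3/2}\tol^{-1})$ by repeatedly deleting sets of nearly
uncorrelated edges. These are the best bounds known to us.

They leave three questions open. Can sparse graphs be handled in time
$n^{3/2-c}$ for some $c>0$? Can the time for dense graphs be brought down to
the size of the input plus the size, $n^{3/2}$, of the sparsifier? And is any
comparable bound true for directed graphs, where effective resistances are not
available? We answer the first two questions affirmatively, the second up to a
factor $n^{o(1)}$. We answer the third affirmatively for Eulerian graphs, and
more generally whenever the random walk reaches the root in polynomial expected
time. We do not prove a matching lower bound.

Our method comes from multilevel Monte Carlo (MLMC)~\cite{heinrich,giles}.
Haji-Ali, Nobile, von Schwerin and Tempone~\cite{hnst} proposed to treat the
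whole MLMC hierarchy as the unknown of an optimization problem. One models work
and variance in terms of mesh parameters, eliminates the numbers of samples,
and minimizes what remains over the mesh parameters and the level separation.
In their setting this improves constant factors. In ours it changes the
exponents that we can prove. A constant level separation would give a
superpolynomial bound on the cost of a sample, and a common resolution for all
local problems would lose the bound $n^{3/2}$. MLMC has previously been used to
reduce the variance of stochastic trace estimators~\cite{fkr,ht}.

Several other ingredients have precedents. The product formula for the
determinant is the one behind Wilson's algorithm~\cite{wilson,ll}, and
Reusken~\cite{reusken} approximated its factors by local linear systems. Random
walks were accelerated with exit distributions by Kelner and
M\k{a}dry~\cite{km} and by Schild~\cite{schild}, and they were stopped at
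random terminal sets in~\cite{dggp}. Combining a local computation with sampled
walks is the principle of bidirectional PageRank estimation~\cite{lbg}. We also
use bit tests for heavy hitters~\cite{cm}, lists of successive minima as
in~\cite{cohen}, and the mixture sampling of Veach and Guibas~\cite{vg}. The
main new steps are a shortcutting scheme that changes the determinant by a
known factor (Lemma~\ref{l:fast}), and an estimator of each pivot whose
variance is \emph{quadratic} in the resolution of the local problem
(Lemma~\ref{l:sample}).

Section~\ref{s:setting} states the problem and the main theorem.
Section~\ref{s:mesh} constructs the meshes and optimizes their separation,
Section~\ref{s:est} defines the estimator, and Section~\ref{s:optres} optimizes
its remaining parameters. Section~\ref{s:res} applies the theorem to graphs and
matrices, and Section~\ref{s:conc} concludes. All proofs are in the appendix.

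\section{Optimal hierarchies for determinants}\label{s:opt}

We formulate the problem for Markov chains, since the construction does not use
symmetry. We first build a family of estimators and then select its parameters
by solving a continuous optimization problem.

\subsection{Problem setting}\label{s:setting}

Let $P$ be the transition matrix of a Markov chain on $\{0,1,\dots,n\}$,
$n\ge3$, given by a list of its $m$ nonzero entries. State $0$ is absorbing,
and a known number $\kappa\ge2$ bounds the expected time to absorption from
every state. We write $[a,b]$ for an interval of states and $P_S$ for a
principal submatrix. The quantity of interest is
\[
 g(P)=\log\det\bigl(I-P_{[1,n]}\bigr),
\]
and it is wanted to additive accuracy $\tol\in(0,1)$.

\begin{example}\label{ex:graph}
Take a directed graph on $[0,n]$ without loops, with arc weights $w(u,v)$
between $1$ and $U$, in which every vertex can reach $0$. For $u\ne0$, put
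$d(u)=\sum_vw(u,v)$ and $P(u,v)=w(u,v)/d(u)$. Let $\tau$ be the sum, over the
spanning arborescences directed towards $0$, of the product of their weights.
The matrix--tree theorem~\cite{tutte} says that
\[
 \log\tau=g(P)+\sum_{u=1}^n\log d(u).
\]
An undirected graph is represented by pairs of opposite arcs, and $\tau$ is
then its weighted number of spanning trees.
\end{example}

\begin{example}\label{ex:matrix}
Let $B$ be a real $n\times n$ matrix with absolute row sums at most
$1-1/\kappa$, and let $B^\pm$ be its entrywise positive and negative parts.
Then
\[
 \det(I-B)=\frac{\det(I-\widehat B)}{\det(I-B^+-B^-)},\qquad
 \widehat B=\begin{pmatrix}B^+&B^-\\B^-&B^+\end{pmatrix},
\]
because $\widehat B$ is similar to the direct sum of $B^++B^-$ and $B^+-B^-$.
Both determinants on the right are of the form $e^{g(P)}$, with the missing
mass in each row sent to state $0$.
\end{example}

For $S\subseteq[1,n]$, let $G^P_S=(I-P_S)^{-1}$. The entry $G^P_S(v,x)$ is the
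expected number of visits to $x$ before leaving $S$ when the chain starts at
$v$. Visits at time zero always count. Hence $G_S^P$ has row sums at most
$\kappa$ and diagonal entries at least $1$. The \emph{exit law} of $S$ from $v$
is the distribution
\[
 u\mapsto\sum_{x\in S}G^P_S(v,x)P(x,u),\qquad u\notin S.
\]

Work is the number of operations on real numbers, including uniform random
draws. We write $A\lesssim B$ if, for an absolute constant $C$,
\[
 A\le B\,\exp\bigl(C\sqrt{\log n\,\log\log n}\bigr)\,\log^C(2\kappa/\tol).
\]
The one algorithmic result that we import is the nearly linear time solver for
row or column diagonally dominant systems.

\begin{proposition}[{\cite{ckppsv,ckkpprs}; see also~\cite{ajss}}]
\label{p:solver}
Let $B$ be a nonnegative $k\times k$ matrix with $s$ nonzero entries, row sums
at most $1$, and $\|(I-B)^{-1}\|_\infty\le\kappa$. Let $\|y\|_\infty\le1$ and
$0<\delta<1/2$. With probability at least $1-\delta$, the vectors $(I-B)^{-1}y$
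and $(I-B^{\mathsf T})^{-1}y$ can be computed to entrywise error $\delta$ with
work $(k+s)\log^{O(1)}(k\kappa/\delta)$.
\end{proposition}

To pass from the usual formulations to this one, let $\xi$ be a sufficiently
high fixed power of $\delta/(k\kappa)$, delete the entries of $B$ below $\xi$,
and multiply the rest by $1-\xi$. The system becomes strictly dominant, and its
solution changes by less than $\delta/2$.

\begin{theorem}[On the work of estimating a determinant]\label{t:main}
There is a randomized algorithm whose output $\mathcal A$ satisfies
$\prob{|\mathcal A-g(P)|>\tol}\le1/10$ and whose work is
\begin{equation}\label{eq:main}
 \lesssim\; m+\min\left\{\Bigl(\frac{mn}{\tol}\Bigr)^{2/3},\;
 \frac{n^{3/2}}{\tol}\right\}.
\end{equation}
\end{theorem}

The median of $O(\log(1/\alpha))$ runs has failure probability at most
$\alpha$. Until Section~\ref{a:inexact}, we treat linear systems as solved
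exactly, with work $\lesssim k+s$. That section accounts for the errors of the
solver.

\subsection{Meshes and level separation}\label{s:mesh}

Fix a level separation $\beta\ge2$, and put
\[
 L=\left\lceil\frac{\log n}{\log\beta}\right\rceil,\qquad
 \Lambda=100\beta\lceil\log_2n\rceil .
\]
The meshes are nested sets of states. The finest is $C_L=[0,n]$. For
$\ell=L,\dots,2$, the mesh $C_{\ell-1}$ contains $0$ and keeps each other state
of $C_\ell$ independently with probability $1/\beta$. The coarsest is
$C_0=\{0\}$. Level $\ell$ is the set $F_\ell=C_\ell\setminus C_{\ell-1}$. We
renumber the states so that \emph{every mesh is an initial interval}. For
$v\in F_\ell$, let $p_v(u)$ be the probability that the chain started at $u$
visits $v$ before $C_{\ell-1}$.

\begin{lemma}\label{l:mesh}
With probability at least $0.98$, for all $1\le\ell\le L$ and all states $u$,
\begin{equation}\label{eq:mesh}
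 |F_\ell|\le100Ln\beta^{\ell-L}
 \qquad\text{and}\qquad
 \sum_{v\in F_\ell}p_v(u)\le\Lambda .
\end{equation}
\end{lemma}

Thus a walk meets few distinct states of one level before it reaches a coarser
one. It may still revisit them many times. The next lemma removes this
difficulty.

\begin{lemma}[On the accelerated chain]\label{l:fast}
Assume~\eqref{eq:mesh}. With work $\lesssim\beta m$, one can compute a chain
$Q$ with $\lesssim\beta m$ nonzero entries, together with the number
$g(P)-g(Q)$. The bound $\kappa$ and the bounds~\eqref{eq:mesh} hold for $Q$ as
well. With probability at least $0.99$, for every $\ell$ and every starting
state, the expected number of steps that $Q$ needs to reach $C_{\ell-1}$ is at
most $\Lambda(6\Lambda)^{L-\ell+1}$.
\end{lemma}

For $v\in F_\ell$, we set $W_v=\Lambda(6\Lambda)^{L-\ell+1}$. This will bound
the expected length of one walk sampled for $v$. With
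$\rho=6\Lambda/\beta=600\lceil\log_2n\rceil$, the first bound
in~\eqref{eq:mesh} gives
\[
 \sum_{v=1}^nW_v\le600L^2\Lambda^2\rho^{L-1}n
 \le17L^2\rho^2\,n\,
 \exp\Bigl(2\log\beta+\frac{\log n\,\log\rho}{\log\beta}\Bigr).
\]
For $\beta=2$, the right side is $n^{\Theta(\log\log n)}$. We instead minimize
the exponent, and from now on take
\begin{equation}\label{eq:beta}
 \beta=\exp\sqrt{\tfrac12\log n\,\log\rho},
 \qquad\text{so that}\qquad
 L\Lambda\lesssim1\quad\text{and}\quad\sum_{v=1}^nW_v\lesssim n .
\end{equation}

\subsection{The multilevel estimator}\label{s:est}

All walks and exit laws now refer to $Q$, and $G_S=G_S^Q$. The \emph{volume}
$\vol(S)$ is the number of nonzero entries of $Q$ in the rows indexed by $S$,
plus the number in the columns indexed by $S$.

Let $\phi_v(u)$ be the probability that a walk from $u$ visits $v$ before any
state smaller than $v$. Since $\phi_v\le p_v$,
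\begin{equation}\label{eq:phisum}
 \sum_{v=1}^n\phi_v(u)\le L\Lambda\lesssim1\qquad\text{for every }u.
\end{equation}
A set $S$ with $v\in S\subseteq[v,n]$ is an \emph{$h$-patch} of $v$ if
$\phi_v\le h$ outside $S$. The resolution $h$ plays the role of a mesh size.
Given an $h_v$-patch $S_v$ of $v$, let $\nu_v$ be its exit law from $v$, and
define
\[
 b_v=\sum_u\nu_v(u)\phi_v(u)\le h_v,\qquad
 \psi_v(u)=\begin{cases}
  G_{S_v}(u,v)/G_{S_v}(v,v),&u\in S_v,\\ 0,&u\notin S_v.
 \end{cases}
\]
Here $\psi_v(u)$ is the probability of visiting $v$ before leaving the patch,
so $\psi_v\le\phi_v$. We show in Section~\ref{a:est} that
\begin{equation}\label{eq:telescope}
 g(Q)=\sum_{\ell=1}^L\sum_{v\in F_\ell}
 \bigl(-\log G_{S_v}(v,v)+\log(1-b_v)\bigr).
\end{equation}
This is a telescoping sum over the meshes. By Schur's determinant formula, the
inner sum is $g_\ell-g_{\ell-1}$, where $g_\ell$ is the value of $g$ for the
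chain observed only on $C_\ell$. The first term of each summand is found by a
linear solve on the patch. The second will be sampled.

Let $\hmin$ be the largest power of two not exceeding $(\tol^2/n)^{1/3}/16$.
The admissible resolutions form the set $\Hset$ of powers of two between
$\hmin$ and $1/16$, inclusive.

\begin{lemma}[On patches]\label{l:patch}
With expected work $\lesssim n/\hmin$, one can construct sets $S_v(h)$, for
$1\le v\le n$ and $h\in\Hset$, such that with probability at least $0.97$ every
$S_v(h)$ is an $h$-patch of $v$ and
\begin{equation}\label{eq:patchsize}
 \sum_v\sum_{h\in\Hset}h\,|S_v(h)|\lesssim n,\qquad
 \sum_v\sum_{h\in\Hset}h\vol(S_v(h))\lesssim m .
\end{equation}
\end{lemma}

\begin{lemma}[On samples]\label{l:sample}
Let $S_v$ be an $h_v$-patch of $v$ with $h_v\le1/16$. Let $\eta\ge0$, and let
$t_v$ be the number of pairs $(x,y)$ with $Q(x,y)\psi_v(y)>\eta$. After
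preprocessing with work
\[
 \lesssim\min\{\vol(S_v),|S_v|^2\}+t_v,
\]
one can draw independent copies of a random variable $Z_v\ge0$, with expected
work $\lesssim W_v$ each, such that
\[
 \E{Z_v}=b_v,\qquad \E{Z_v^2}\le\min\{V_v,1/7\},\qquad
 \text{where }V_v=4h_v^2+\eta\|\psi_v\|_1 .
\]
\end{lemma}

The indicator that a walk returns to $v$ also has mean $b_v$, but its variance
can be of order $h_v$. The improvement to $h_v^2$ is what takes the exponent
below $3/2$.

Put $J=\lceil\log_2(4n/\tol)\rceil$. From independent copies
$Z_v^{(1)},\dots,Z_v^{(J)}$, form
\[
 Y_v=\sum_{j=1}^J\frac{Z_v^{(1)}\cdots Z_v^{(j)}}{j},
\]
whose mean is a partial sum of the series for $-\log(1-b_v)$. With $M_v$
independent copies $Y_{v,i}$ for each $v$, the estimator is
\begin{equation}\label{eq:estimator}
 \mathcal A=\bigl(g(P)-g(Q)\bigr)-\sum_{v=1}^n
 \Bigl(\log G_{S_v}(v,v)+\frac1{M_v}\sum_{i=1}^{M_v}Y_{v,i}\Bigr).
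\end{equation}

\subsection{Optimal resolutions and numbers of samples}\label{s:optres}

Lemma~\ref{l:sample} offers two bounds on the cost of a patch, its volume and
its squared size. At resolution $h\in\Hset$ they are at most $c_vh^{-\gamma}$,
where respectively
\begin{equation}\label{eq:cv}
 \gamma=1,\quad c_v=\sum_{h\in\Hset}h\vol(S_v(h)),
 \qquad\text{or}\qquad
 \gamma=2,\quad c_v=\Bigl(\sum_{h\in\Hset}h\,|S_v(h)|\Bigr)^2 .
\end{equation}
Following the approach of~\cite{hnst}, we drop the discrete constraints for the
moment. We also ignore the terms that involve $\eta$.

\begin{problem}\label{pr:opt}
Given positive numbers $\gamma$, $c_v$ and $W_v$, find positive real numbers
$h_v$ and $M_v$ that minimize
\[
 \mathcal W=\sum_{v=1}^n\bigl(c_vh_v^{-\gamma}+M_vW_v\bigr)
 \qquad\text{subject to}\qquad
 \sum_{v=1}^n\frac{h_v^2}{M_v}\le\tol^2 .
\]
\end{problem}

\begin{theorem}[On the optimal hierarchy]\label{t:opt}
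Let $K=\sum_vc_v^{1/(\gamma+1)}W_v^{\gamma/(2\gamma+2)}$.
Problem~\ref{pr:opt} is solved by
\[
 h_v^*=\Bigl(\frac{\gamma\tol^2}{2K}\Bigr)^{\frac1{\gamma+2}}
 \Bigl(\frac{c_v}{\sqrt{W_v}}\Bigr)^{\frac1{\gamma+1}},\qquad
 M_v^*=\frac{h_v^*}{\tol^2\sqrt{W_v}}\sum_uh_u^*\sqrt{W_u},
\]
and its value is
\[
 \mathcal W^*=\Bigl(1+\frac2\gamma\Bigr)
 \Bigl(\frac\gamma2\Bigr)^{\frac2{\gamma+2}}
 K^{\frac{2\gamma+2}{\gamma+2}}\,\tol^{-\frac{2\gamma}{\gamma+2}} .
\]
\end{theorem}

\begin{corollary}\label{c:work}
Assume~\eqref{eq:beta} and~\eqref{eq:patchsize}, and take $c_v$
from~\eqref{eq:cv}. Then $\mathcal W^*\lesssim(mn/\tol)^{2/3}$ for $\gamma=1$,
and $\mathcal W^*\lesssim n^{3/2}/\tol$ for $\gamma=2$.
\end{corollary}

\begin{remark}[On the discrete constraints]\label{r:round}
The algorithm of Theorem~\ref{t:main} uses the value of $\gamma$ that gives the
smaller bound in Corollary~\ref{c:work}. It sets $\eta=0$ if $\gamma=1$, and
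$\eta=\tol/\sqrt n$ if $\gamma=2$. It lets $h_v$ be the largest element of
$\Hset$ not exceeding $\max\{h_v^*,\hmin\}$. It then
evaluates~\eqref{eq:estimator} with $S_v=S_v(h_v)$ and
\begin{equation}\label{eq:M}
 M_v=\left\lceil\frac{1600}{\tol^2}\sqrt{\frac{V_v}{W_v}}\,
 \sum_u\sqrt{V_uW_u}\right\rceil .
\end{equation}
Section~\ref{a:main} shows that these choices achieve~\eqref{eq:main}.
\end{remark}

\begin{remark}[On uniform resolutions]
For $\gamma=1$, a common resolution would give the same bound. For $\gamma=2$,
it would give the model work
$2(\sum_vc_v)^{1/2}\sum_v\sqrt{W_v}/\tol$. One patch on a coarse level may
contain a fixed fraction of all states, and this expression is then at least of
order $n^2/\tol$.
\end{remark}

\section{Results for the examples}\label{s:res}

A weighted directed graph is \emph{Eulerian} if the total weights entering and
leaving each vertex agree. Undirected graphs are a special case.

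\begin{corollary}\label{c:examples}
With probability at least $3/4$, each of the following numbers can be estimated
within a factor $e^{\pm\tol}$ with the work~\eqref{eq:main}, where $m$ is the
size of the input:
\begin{enumerate}
\item the weighted number of spanning trees of a connected undirected graph, or
of arborescences of a connected Eulerian graph, with weights between $1$ and
$U$; here $\kappa=2n^3U$;
\item the number of Euler circuits of a connected, simple, unweighted Eulerian
directed graph; here $\kappa=2n^3$;
\item the determinant $\det(I-B)$ of Example~\ref{ex:matrix}.
\end{enumerate}
\end{corollary}

Table~\ref{tbl} compares the first item with earlier bounds. At fixed accuracy,
the first term in the minimum is the smaller one when $m\le n^{5/4}$. The work
is almost linear in the input size when $m\ge n^{3/2}$. These are asymptotic
statements, and we report no numerical experiments.

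\begin{table}[h]
\centering
\begin{tabular}{|l|l|c|}
\hline
Method & Work & Eulerian directed graphs\\ \hline
One linear solve per pivot & $mn$ & yes\\
Durfee et al.~\cite{dppr} & $n^2\tol^{-2}$ & no\\
Chu et al.~\cite{cgpssw} & $m+n^{15/8}\tol^{-7/4}$ & no\\
Liu, Peng and Yang~\cite{lpy} & $m^{3/2}\tol^{-1}$ & no\\ \hline
This work, $\gamma=1$ & $(mn)^{2/3}\tol^{-2/3}$ & yes\\
This work, $\gamma=2$ & $m+n^{3/2}\tol^{-1}$ & yes\\ \hline
\end{tabular}
\caption{Work for counting spanning trees with polynomially bounded weights.
Logarithmic and $n^{o(1)}$ factors are omitted.}
\label{tbl}
\end{table}

\section{Conclusions}\label{s:conc}

We have written a Laplacian determinant as a multilevel sum and optimized the
hierarchy used to estimate it. At fixed accuracy, this lowers the exponent for
counting spanning trees from $3/2$ to $4/3$ on sparse graphs, and from $15/8$
to $3/2$ in general, apart from the almost linear cost of the input. The same
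bounds hold for Eulerian directed graphs.

Theorem~\ref{t:opt} establishes optimality only within the work model of
Problem~\ref{pr:opt}, so the true complexity of the counting problem remains
open. It also remains open to remove the dependence on $\kappa$, which can be
exponential in $n$ for directed graphs that are not Eulerian.

\appendix
\section{Derivations and proofs}

\subsection{Meshes and the accelerated chain}

\begin{proof}[Proof of Lemma~\ref{l:mesh}]
We have $\E{|F_\ell|}\le n\beta^{\ell-L}$. Markov's inequality, applied to
$\sum_\ell|F_\ell|\beta^{L-\ell}$, gives the first bound for all $\ell$ with
probability at least $0.99$. Since $\beta^L\ge n$ and
$L\le\lceil\log_2n\rceil$, it implies $|F_1|\le\Lambda$. This proves the second
bound for $\ell=1$.

Let $\ell\ge2$. Run the chain from $u$, independently of the meshes. Let $X$ be
the number of distinct states of $F_\ell$ visited before $C_{\ell-1}$.
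Condition on the trajectory and on $C_\ell$, and list the visited states of
$C_\ell$ in order of first visit. Each nonzero state in the list belongs to
$C_{\ell-1}$ independently with probability $1/\beta$. Hence
$\prob{X>s}\le e^{-s/\beta}$ for $s\ge0$, and $\E{e^{X/(2\beta)}}\le2$.

The sum $\sum_{v\in F_\ell}p_v(u)$ is the conditional mean of $X$ given the
meshes. By Jensen's and Markov's inequalities, it exceeds $\Lambda$ with
probability at most $2e^{-\Lambda/(2\beta)}\le2n^{-50}$. A union bound over at
most $n^2$ pairs $(u,\ell)$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:fast}]
In this proof $p_v$ refers to the chain $P$.

\emph{Step 1: sets to be skipped.}
We construct sets $D_v$, with $v\in D_v\subseteq[v,n]$, such that with
probability at least $0.99$,
\begin{equation}\label{eq:D}
 p_v(u)\le1/2\qquad\text{whenever }u>v\text{ and }u\notin D_v .
\end{equation}
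Name each state by a string of $\lceil\log_2(n+1)\rceil$ signs, and start with
$D_v=\{v\}$. For each level $\ell$, repeat the following
$\lceil\log_2(100n^2)\rceil$ times. Assign the states of $F_\ell$ independently
and uniformly to $\lceil16\Lambda\rceil$ buckets. For each bucket $B$ and each
position $i$, compute the function that equals $0$ on $C_{\ell-1}$, equals the
$i$th sign of the name on $B$, and is $P$-harmonic elsewhere. This takes one
linear solve. At a state $u$, the signs of the functions for $B$ spell a
string. If that string names some $v\in B$ with $v<u$, add $u$ to $D_v$.

Suppose that $v\in F_\ell$, $u>v$ and $p_v(u)>1/2$. In one repetition, let $q$
be the probability that the chain from $u$ visits another state in the bucket
of $v$ before $C_{\ell-1}$. By~\eqref{eq:mesh}, $\E{q}\le1/16$, so $q\le1/8$
with probability at least $1/2$. The first state that the chain meets in
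$B\cup C_{\ell-1}$ is $v$ with probability at least $p_v(u)-q$, and another
state of $B$ with probability at most $q$. If $q\le1/8$, each function for $B$
therefore has at $u$ the corresponding sign of $v$, with absolute value at
least $p_v(u)-2q>1/4$. In that case $u$ is added to $D_v$. A union bound over
the pairs $(u,v)$ proves~\eqref{eq:D}.

The number of solves is $\lesssim\beta$. A state is added to at most one set
per bucket, repetition and level, so it lies in $\lesssim\beta$ of the sets
$D_v$.

\emph{Step 2: the chain.}
Let $Q(0,0)=1$. For $v\ge1$, let $Q(v,\cdot)$ be the exit law of $D_v$ from $v$
under $P$. By the overlap bound just proved, the rows $G^P_{D_v}(v,\cdot)$ and
the matrix $Q$ are computed with work $\lesssim\beta m$, and $Q$ has
$\lesssim\beta m$ nonzero entries. Comparing entries inside and outside $D_v$
shows that
\[
 (I-Q)(v,\cdot)=\sum_{x\in D_v}G^P_{D_v}(v,x)\,(I-P)(x,\cdot).
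\]
Because $D_v\subseteq[v,n]$, the matrix $I-Q_{[1,n]}$ is an upper triangular
matrix times $I-P_{[1,n]}$. Consequently
\[
 g(P)-g(Q)=-\sum_{v=1}^n\log G^P_{D_v}(v,v).
\]

By the strong Markov property, $Q$ is the chain $P$ observed at successive exit
times. A step from $x$ skips only states in $[x,n]$, so the two chains enter
any initial interval at the same moment. The absorption times of $Q$, and its
probabilities of visiting $v\in F_\ell$ before $C_{\ell-1}$, are therefore at
most those of $P$.

\emph{Step 3: the number of steps.}
Assume~\eqref{eq:D}. Let $T_\ell$ be the largest expected number of steps that
$Q$ needs to reach $C_{\ell-1}$, so that $T_{L+1}=0$. Start $Q$ at $u$ and stop
it in $C_{\ell-1}$. Call a step from $v\in F_\ell$ an \emph{ascent} if it leads
to a state larger than $v$. That state lies outside $D_v$, so the chain then
returns to $v$ with probability at most $1/2$. The probability of at least $j$
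ascents from $v$ is thus at most $2^{1-j}p_v(u)$. Summing over $j$ and $v$, the
expected number of ascents is at most $2\Lambda$.

Cut the trajectory after each ascent. A piece first travels to $C_\ell$, which
takes at most $T_{\ell+1}$ steps in conditional expectation. Since $Q(v,v)=0$
for $v\ge1$ and $C_\ell$ is an initial interval, its remaining steps depart
from a strictly decreasing sequence of states of $F_\ell$. These states are
distinct, so~\eqref{eq:mesh} bounds their conditional expected number by
$\Lambda$. The pieces begin at stopping times, and therefore
\[
 T_\ell\le(1+2\Lambda)(T_{\ell+1}+\Lambda)\le3\Lambda(T_{\ell+1}+\Lambda).
\]
Downward induction gives $T_\ell\le\Lambda(6\Lambda)^{L-\ell+1}$.
\end{proof}

\subsection{Patches and samples}\label{a:est}

We store each row of $Q$ sorted by index, with its partial sums, and each
column sorted by value. This takes work $\lesssim m$ once. Afterwards, looking
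up an entry or sampling a step takes work $O(\log n)$.

\begin{proof}[Proof of~\eqref{eq:telescope}]
By Cramer's rule,
\[
 G_{[v,n]}(v,v)=\frac{\det(I-Q_{[v+1,n]})}{\det(I-Q_{[v,n]})},
 \qquad\text{so}\qquad
 g(Q)=-\sum_{v=1}^n\log G_{[v,n]}(v,v).
\]
Split the visits to $v$ into those before and after the first exit from $S_v$.
This gives
\[
 G_{[v,n]}(v,v)=G_{S_v}(v,v)+b_v\,G_{[v,n]}(v,v),
\]
and the identity follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:patch}]
Build a random tree rooted at $0$ as follows. From every state $x\ge1$, run an
independent walk until it first reaches a smaller state, and make that state
the parent of $x$. The expected work is $\lesssim\sum_xW_x\lesssim n$.

Count every state among its own ancestors. The ancestors of $u$ form a
decreasing sequence, and each link in it uses a different walk. By the strong
Markov property, they have the law of the successive minima of a single walk
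from $u$. Hence $v$ is an ancestor of $u$ with probability exactly $\phi_v(u)$.
By~\eqref{eq:phisum}, all pairs of a state and one of its ancestors can be
listed with expected work $\lesssim n$.

Put $a=\log(100n^2|\Hset|)\lesssim1$, and build $\lceil a/\hmin\rceil$
independent trees. Let $S_v(h)$ consist of the states that have $v$ as an
ancestor in at least one of the first $\lceil a/h\rceil$ trees. Then
$v\in S_v(h)\subseteq[v,n]$. A state $u$ with $\phi_v(u)>h$ is missed with
probability at most $e^{-a}$. All the sets are therefore patches,
simultaneously, with probability at least $0.99$.

For fixed $u$ and $h$, the expected number of sets $S_v(h)$ containing $u$ is
at most $\lceil a/h\rceil L\Lambda\lesssim1/h$. Thus both bounds
in~\eqref{eq:patchsize} hold in expectation. By Markov's inequality, each holds
up to a factor $100$ with probability at least $0.99$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:sample}]
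We omit the subscript $v$ from $S$, $h$, $b$, $\nu$, $\phi$ and $\psi$, and we
put $s=\|\psi\|_1\ge1$.

\emph{Step 1: an additive functional.}
Let $f(x)=(Q\psi)(x)$ if $x>v$ and $x\notin S$, and let $f(x)=0$ otherwise. The
function $\Phi=\phi-\psi\ge0$ vanishes on $[0,v]$. Since $\phi$ is harmonic on
$[v+1,n]$ and $\psi$ is harmonic on $S\setminus\{v\}$, we have
$\Phi=f+Q\Phi$ on $[v+1,n]$. Let $T$ be the first time that a walk $(X_t)$ lies
in $[0,v]$. Then
\begin{equation}\label{eq:Phi}
 \Phi(x)=\mathrm{E}\Bigl[\,\sum_{t<T}f(X_t)\Bigm|X_0=x\Bigr].
\end{equation}
Outside $S$ we have $\Phi=\phi\le h$. Also, $\Phi(v)=0$ and $\Phi$ is harmonic
on $S\setminus\{v\}$. By the maximum principle,
\begin{equation}\label{eq:maxprinciple}
 0\le f\le\Phi\le h\qquad\text{everywhere.}
\end{equation}
As $\nu$ is supported outside $S$, we have $b=\sum_u\nu(u)\Phi(u)$.

\emph{Step 2: evaluating $f$ by sampling.}
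Call $(x,y)$ \emph{heavy} if $Q(x,y)\psi(y)>\eta$. For $x>v$ outside $S$, let
$f^{\mathrm H}(x)$ be the sum of $Q(x,y)\psi(y)$ over the heavy pairs $(x,y)$.
Draw $y$ from the distribution $\pi_x(y)=\frac12Q(x,y)+\frac12\psi(y)/s$, and
set
\[
 \widehat f(x)=f^{\mathrm H}(x)+
 \frac{Q(x,y)\psi(y)}{\pi_x(y)}\,\mathbf 1\{(x,y)\text{ is not heavy}\}.
\]
For all other $x$, set $\widehat f(x)=0$. Then $\widehat f(x)$ is nonnegative
and has mean $f(x)$. We have $\pi_x(y)\ge Q(x,y)/2$. By the
arithmetic--geometric mean inequality, we also have
$\pi_x(y)\ge\sqrt{Q(x,y)\psi(y)/s}$. Hence
\[
 \widehat f(x)\le h+r,\qquad\text{where }r=\min\{2,\sqrt{\eta s}\}.
\]

\emph{Step 3: the moments.}
Draw $X_0$ from $\nu$ and return $Z_v=\sum_{t<T}\widehat f(X_t)$. Each
evaluation of $\widehat f$ uses fresh randomness, independent of the walk.
By~\eqref{eq:Phi}, $\E{Z_v}=b$. Expand the square, and
apply~\eqref{eq:Phi} and~\eqref{eq:maxprinciple} to the part of the sum after
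time $t$. This gives
\begin{equation}\label{eq:second}
 \E{Z_v^2}=\mathrm{E}\Bigl[\,\sum_{t<T}\widehat f(X_t)
 \bigl(\widehat f(X_t)+2\Phi(X_{t+1})\bigr)\Bigr]
 \le(3h+r)\,b\le(3h+r)\,h .
\end{equation}
The right side is at most $35/256<1/7$. It is also at most
$3h^2+h\sqrt{\eta s}\le V_v$.

\emph{Step 4: the work.}
Extract $Q_S$ by scanning the rows in $S$ or by looking up all pairs in $S$,
whichever is cheaper. Two solves give the row and the column of $G_S$ at $v$,
and hence $\psi$. For each $y\in S$, the heavy pairs $(x,y)$ form an initial
part of the sorted column of $y$. We therefore obtain a searchable table of the
nonzero values of $f^{\mathrm H}$ with work $\lesssim|S|+t_v$.

To sample from $\nu$, choose $x\in S$ with probability
$G_S(v,x)\bigl(1-\sum_{y\in S}Q(x,y)\bigr)$, and then sample row $x$
conditioned to lie outside $S$. If that row has $k$ nonzero entries in $S$, its
other entries form at most $k+1$ intervals. The masses of these intervals are
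differences of stored partial sums. We tabulate them for all $x\in S$, which
stays within the stated preprocessing work.

A draw from $\nu$, a step of the walk, and an evaluation of $\widehat f$ now
each take a bounded number of binary searches. Finally, if $v\in F_\ell$, then
$C_{\ell-1}\subseteq[0,v]$, so $\E{T}\le W_v$.
\end{proof}

\subsection{The optimal hierarchy}

\begin{proof}[Proof of Theorem~\ref{t:opt}]
Fix the resolutions and put $x=\sum_vh_v\sqrt{W_v}$. By the Cauchy--Schwarz
inequality, every feasible choice of sample numbers satisfies
$\sum_vM_vW_v\ge x^2/\tol^2$. Equality holds for
$M_v=xh_v/(\tol^2\sqrt{W_v})$. This is the usual MLMC
allocation~\cite{giles,hnst}.

Next, H\"older's inequality gives
\[
 K=\sum_v\bigl(c_vh_v^{-\gamma}\bigr)^{\frac1{\gamma+1}}
 \bigl(h_v\sqrt{W_v}\bigr)^{\frac\gamma{\gamma+1}}
 \le\Bigl(\sum_vc_vh_v^{-\gamma}\Bigr)^{\frac1{\gamma+1}}
 x^{\frac\gamma{\gamma+1}},
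\]
with equality for $h_v=(x/K)(c_v/\sqrt{W_v})^{1/(\gamma+1)}$. It remains to
minimize $K^{\gamma+1}x^{-\gamma}+x^2/\tol^2$ over $x>0$. The minimum is
attained at $x^{\gamma+2}=\gamma K^{\gamma+1}\tol^2/2$ and equals
$(1+2/\gamma)x^2/\tol^2$. Substitution gives the stated formulas.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:work}]
By H\"older's inequality, \eqref{eq:beta} and~\eqref{eq:patchsize},
\begin{align*}
 K&\le\Bigl(\sum_vc_v\Bigr)^{1/2}\Bigl(\sum_vW_v\Bigr)^{1/4}n^{1/4}
 \lesssim\sqrt{mn}&&\text{for }\gamma=1,\\
 K&\le\Bigl(\sum_v\sqrt{c_v}\Bigr)^{2/3}\Bigl(\sum_vW_v\Bigr)^{1/3}
 \lesssim n&&\text{for }\gamma=2.
\end{align*}
Insert these bounds in Theorem~\ref{t:opt}.
\end{proof}

\subsection{Error and work of the algorithm}\label{a:main}

We now prove Theorem~\ref{t:main} for exact solves, with the parameters of
Remark~\ref{r:round}. The conclusions of Lemmas~\ref{l:mesh}, \ref{l:fast}
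and~\ref{l:patch} hold together with probability at least $0.94$. Condition on
any outcome for which they hold. Since Lemma~\ref{l:patch} covers all
$h\in\Hset$ at once, it does not matter that $h_v$ depends on the sets
$S_v(h)$.

\paragraph{Error.}
We have $\E{Y_v}=\sum_{j\le J}b_v^j/j$, which differs from $-\log(1-b_v)$ by at
most $2^{-J}$. By~\eqref{eq:telescope}, the bias of $\mathcal A$ is at most
$n2^{-J}\le\tol/4$. Since $\E{Z_v^2}\le1/4$, Minkowski's inequality gives
\[
 \E{Y_v^2}^{1/2}\le\sum_{j\ge1}\E{Z_v^2}^{j/2}\le2\sqrt{V_v}.
\]
By~\eqref{eq:M}, the variance of $\mathcal A$ is at most
$\sum_v4V_v/M_v\le\tol^2/400$. By Chebyshev's inequality, the statistical error
exceeds $\tol/2$ with probability at most $0.01$.

\paragraph{Work of preprocessing.}
Let $\overline{\mathcal W}$ denote the minimum in~\eqref{eq:main}. Then
$\mathcal W^*\lesssim\overline{\mathcal W}$. As $m\ge n$, we also have
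$\overline{\mathcal W}\ge n^{4/3}\tol^{-2/3}$. The chain $Q$ costs
$\lesssim m$, and the patches have expected cost
$\lesssim n/\hmin\lesssim\overline{\mathcal W}$.

For each $v$, either $h_v=1/16$ or $h_v>h_v^*/2$. In the first case we bound
the cost of the patch by its volume and use~\eqref{eq:patchsize}. In the second
we use~\eqref{eq:cv}. This gives
\[
 \sum_v\min\{\vol(S_v),|S_v|^2\}
 \lesssim m+\sum_vc_v(h_v^*)^{-\gamma}\le m+\mathcal W^* .
\]
For $\gamma=1$, the same argument bounds $\sum_v\vol(S_v)$, and
$t_v\le\vol(S_v)$. For $\gamma=2$, we use $\psi_v\le\phi_v$
and~\eqref{eq:phisum} to obtain
\[
 \sum_vt_v\le\frac1\eta\sum_{x,y}Q(x,y)\sum_v\psi_v(y)
 \le\frac{(n+1)L\Lambda}\eta\lesssim\frac{n^{3/2}}{\tol}.
\]

\paragraph{Work of sampling.}
We have $\sqrt{V_v}\le2h_v^*+2\hmin+\sqrt{\eta\|\psi_v\|_1}$, and
$\sum_v\|\psi_v\|_1\lesssim n$ by~\eqref{eq:phisum}. Apply the Cauchy--Schwarz
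inequality to the last two terms and use~\eqref{eq:beta}. Then
\begin{align*}
 \sum_vM_vW_v
 &\le\sum_vW_v+\frac{1600}{\tol^2}\Bigl(\sum_v\sqrt{V_vW_v}\Bigr)^2\\
 &\lesssim n+\frac1{\tol^2}\Bigl(\sum_vh_v^*\sqrt{W_v}\Bigr)^2
 +\frac{n^2\hmin^2}{\tol^2}+\frac{n^2\eta}{\tol^2}.
\end{align*}
The second term is at most $\mathcal W^*$, and the third is at most
$n^{4/3}\tol^{-2/3}$. The fourth is zero for $\gamma=1$ and $n^{3/2}/\tol$ for
$\gamma=2$. Since $J\lesssim1$, the expected sampling work is
$\lesssim\overline{\mathcal W}$.

Finally, stop the algorithm and return $0$ if its work exceeds $100$ times the
sum of these bounds. By Markov's inequality, this adds at most $0.01$ to the
failure probability. The bound~\eqref{eq:main} then holds on every run.

\subsection{Inexact linear solves}\label{a:inexact}

Apply Proposition~\ref{p:solver} with $\delta=(\tol/(n\kappa))^c$, for a
sufficiently large absolute constant $c$. The number of solves is polynomial in
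$n$, so all of them succeed with probability at least $0.99$. We replace
negative computed entries of a Green matrix by zero, normalize computed exit
laws, and clip the computed values of $\psi_v$ to lie between $0$ and $1$. Exit
laws then have $\ell_1$ error $O(n\delta)$. Diagonal entries of Green matrices
are at least $1$, so their logarithms and the values of $\psi_v$ have error
$O(\delta)$.

\paragraph{The accelerated chain.}
The sign tests in Lemma~\ref{l:fast} have margin $1/4$, so~\eqref{eq:D} is
unaffected. Let $Q$ be the exact chain for the computed sets $D_v$, and let
$\widetilde Q$ be the computed chain. It has the same bound on the number of
nonzero entries, and $\|\widetilde Q-Q\|_\infty=O(n\delta)$. A Neumann series
gives, for all $S\subseteq[1,n]$,
\[
 \bigl\|G_S^{\widetilde Q}-G_S^Q\bigr\|_\infty=O(n\kappa^2\delta).
\]
Expected hitting times are row sums of these matrices, and visiting
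probabilities are ratios $G_S(u,v)/G_S(v,v)$. Hence all bounds of
Lemma~\ref{l:fast} hold for $\widetilde Q$ up to a factor $2$. Moreover,
\[
 g(\widetilde Q)-g(Q)
 =\log\det\bigl(I-G^Q_{[1,n]}(\widetilde Q-Q)_{[1,n]}\bigr)
 =O(n^2\kappa\delta),
\]
because the subtracted matrix has eigenvalues of modulus $O(n\kappa\delta)$.
The rest of the algorithm is run and analyzed with $\widetilde Q$ as its chain.

\paragraph{The samples.}
In Lemma~\ref{l:sample}, define $f$, the heavy pairs, $\pi_x$ and $V_v$ from
the computed $\psi$, and define $\Phi$ by~\eqref{eq:Phi}. Then $f$ remains
nonnegative and changes by $O(\delta)$, so $\Phi$ changes by $O(\kappa\delta)$.
In particular, $f\le\Phi\le1.1\,h$. The computation~\eqref{eq:second} remains
valid with $1.1\,h$ in place of $h$. Thus
$\E{Z_v^2}\le1.21\min\{V_v,1/7\}<1/4$, and the failure probability in
Chebyshev's inequality is at most $0.02$.

The means of $Z_v$ and $Y_v$ change by $O(n\kappa\delta)$. The sums
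$\sum_v\psi_v(y)$ change by $O(n\delta)$, so the work bounds persist. For large
$c$, all the additional bias is at most $\tol/4$. The total error is therefore
at most $\tol$, except with probability
\[
 0.06+0.02+0.01+0.01=0.1 .
\]
The four terms account for the three lemmas, the statistical error, the limit
on the work, and the solver. This proves Theorem~\ref{t:main}.\qed

\subsection{The examples}

\begin{proof}[Proof of Corollary~\ref{c:examples}]
In a connected Eulerian graph, let $x(u)$ be the expected time to reach $0$
from $u$. Then $x(0)=0$, and $\sum_vw(u,v)(x(u)-x(v))=d(u)$ for $u\ne0$.
Multiply by $x(u)$ and sum over $u$. Since entering and leaving weights agree,
\[
 \frac12\sum_{u,v}w(u,v)\bigl(x(u)-x(v)\bigr)^2
 =\sum_{u\ne0}d(u)x(u)\le n^2U\|x\|_\infty .
\]
A maximizer of $x$ is joined to $0$ by a path of at most $n$ arcs, each of
weight at least $1$. By the Cauchy--Schwarz inequality along this path, the
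left side is at least $\|x\|_\infty^2/(2n)$. Hence $\|x\|_\infty\le2n^3U$, and
the first item follows from Example~\ref{ex:graph} and Theorem~\ref{t:main}.

By the BEST theorem~\cite{best}, a connected unweighted Eulerian directed graph
has $\tau\prod_u(d(u)-1)!$ Euler circuits, where $d(u)$ is the out-degree. This
gives the second item. For the third, apply Theorem~\ref{t:main} with tolerance
$\tol/2$ to the two determinants in Example~\ref{ex:matrix}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{best}
T.~van Aardenne-Ehrenfest, N.~G. de Bruijn:
Circuits and trees in oriented linear graphs.
Simon Stevin 28 (1951).

\bibitem{ajss}
A.~Ahmadinejad, A.~Jambulapati, A.~Saberi, A.~Sidford:
Perron--Frobenius theory in nearly linear time: positive eigenvectors,
M-matrices, graph kernels, and other applications.
SODA (2019).

\bibitem{cgpssw}
T.~Chu, Y.~Gao, R.~Peng, S.~Sachdeva, S.~Sawlani, J.~Wang:
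Graph sparsification, spectral sketches, and faster resistance computation,
via short cycle decompositions.
FOCS (2018).

\bibitem{cohen}
E.~Cohen:
Size-estimation framework with applications to transitive closure and
reachability.
J. Comput. System Sci. 55 (1997).

\bibitem{ckkpprs}
M.~B. Cohen, J.~Kelner, R.~Kyng, J.~Peebles, R.~Peng, A.~B. Rao, A.~Sidford:
Solving directed Laplacian systems in nearly-linear time through sparse LU
factorizations.
FOCS (2018).

\bibitem{ckppsv}
M.~B. Cohen, J.~Kelner, J.~Peebles, R.~Peng, A.~Sidford, A.~Vladu:
Faster algorithms for computing the stationary distribution, simulating random
walks, and more.
FOCS (2016).

\bibitem{cm}
G.~Cormode, S.~Muthukrishnan:
What's hot and what's not: tracking most frequent items dynamically.
ACM Trans. Database Syst. 30 (2005).

\bibitem{dggp}
D.~Durfee, Y.~Gao, G.~Goranci, R.~Peng:
Fully dynamic spectral vertex sparsifiers and applications.
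STOC (2019).

\bibitem{dppr}
D.~Durfee, J.~Peebles, R.~Peng, A.~B. Rao:
Determinant-preserving sparsification of SDDM matrices with applications to
counting and sampling spanning trees.
FOCS (2017).

\bibitem{fkr}
A.~Frommer, M.~N. Khalil, G.~Ramirez-Hidalgo:
A multilevel approach to variance reduction in the stochastic estimation of the
trace of a matrix.
SIAM J. Sci. Comput. 44 (2022).

\bibitem{giles}
M.~B. Giles:
Multilevel Monte Carlo path simulation.
Oper. Res. 56 (2008).

\bibitem{hnst}
A.-L. Haji-Ali, F.~Nobile, E.~von Schwerin, R.~Tempone:
Optimization of mesh hierarchies in multilevel Monte Carlo samplers.
arXiv:1403.2480 (2014).

\bibitem{ht}
E.~Hallman, D.~Troester:
A multilevel approach to stochastic trace estimation.
Linear Algebra Appl. 638 (2022).

\bibitem{heinrich}
S.~Heinrich:
Monte Carlo complexity of global solution of integral equations.
J. Complexity 14 (1998).

\bibitem{km}
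J.~A. Kelner, A.~M\k{a}dry:
Faster generation of random spanning trees.
FOCS (2009).

\bibitem{kirchhoff}
G.~Kirchhoff:
\"Uber die Aufl\"osung der Gleichungen, auf welche man bei der Untersuchung der
linearen Vertheilung galvanischer Str\"ome gef\"uhrt wird.
Ann. Phys. Chem. 72 (1847).

\bibitem{ll}
G.~F. Lawler, V.~Limic:
Random Walk: A Modern Introduction.
Cambridge University Press (2010).

\bibitem{lpy}
Y.~P. Liu, R.~Peng, J.~Yang:
Approximate spanning tree counting from uncorrelated edge sets.
arXiv preprint (2025).

\bibitem{lbg}
P.~Lofgren, S.~Banerjee, A.~Goel:
Personalized PageRank estimation and search: a bidirectional approach.
WSDM (2016).

\bibitem{reusken}
A.~Reusken:
Approximation of the determinant of large sparse symmetric positive definite
matrices.
SIAM J. Matrix Anal. Appl. 23 (2002).

\bibitem{schild}
A.~Schild:
An almost-linear time algorithm for uniform random spanning tree generation.
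STOC (2018).

\bibitem{tutte}
W.~T. Tutte:
The dissection of equilateral triangles into equilateral triangles.
Proc. Cambridge Philos. Soc. 44 (1948).

\bibitem{vg}
E.~Veach, L.~J. Guibas:
Optimally combining sampling techniques for Monte Carlo rendering.
SIGGRAPH (1995).

\bibitem{wilson}
D.~B. Wilson:
Generating random spanning trees more quickly than the cover time.
STOC (1996).

\end{thebibliography}

\end{document}
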